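# Strange attractors and universal dynamics in the Navier–Stokes equations with steady forcing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the incompressible Navier–Stokes equations on the flat torus of any dimension $d\ge2$, with any fixed viscosity. We prove that every smooth flow on a closed manifold occurs on an attracting invariant manifold for some time-independent force, up to a constant time change and an arbitrarily small $C^r$ error. In particular, hyperbolic strange attractors of arbitrarily large dimension exist for open sets of forces. The proof constructs a highly degenerate steady state and rescales its unfolding.

## 1. Introduction

On $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $d\ge 2$, consider
$$\partial_tu+(u\cdot\nabla)u+\nabla p=\nu\Delta u+f(x),\qquad \operatorname{div}u=0. \tag{NS}$$
Velocities and forces are divergence-free and have mean zero, and $H^\sigma$ denotes the Sobolev space of such fields. Fix $s>d/2$. For $f\in H^{s-1}$, (NS) defines a smooth local semiflow on $H^s$.

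Ruelle and Takens [18] proposed in 1971 that viscous fluids become turbulent by developing strange attractors. We settle the underlying existence question for (NS): does it have a strange attractor for some steady force?

### Previous results

- The recent preprint [2] constructs a homoclinic tangle for the Navier–Stokes equations on tori. This gives symbolic dynamics and positive topological entropy. A tangle produces a chaotic set of saddle type, and does not by itself produce an attractor. (My comparison rests on an excerpt of [2].)
- Vakulenko [20, 21] realizes arbitrary hyperbolic dynamics in Marangoni and Boussinesq convection, using Poláčik's method of realization of vector fields [16]. Those systems contain an additional temperature equation, which the constructions use.
- Torres de Lizaur [19] realizes arbitrary dynamics approximately in the inviscid Euler equations, on specially chosen Riemannian manifolds of high dimension.
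- Bedrossian and Punshon-Smith [3] obtain a positive Lyapunov exponent for stochastically forced Galerkin truncations.
- Lower bounds on the dimension of the global attractor, such as [14], count unstable directions of a steady state. They do not show that typical solutions are chaotic.

To my knowledge, neither a strange attractor nor an open set of chaotic initial data was known for (NS).

### New results

Call a compact invariant manifold $\mathcal M$ *attracting* if there are $C,\gamma>0$ with the following property. Every solution $u$ starting in some neighbourhood of $\mathcal M$ is global, and there is a solution $v$ in $\mathcal M$ with
$$\|u(t)-v(t)\|\le Ce^{-\gamma t}\operatorname{dist}(u(0),\mathcal M),\qquad t\ge0. \tag{1}$$

**Theorem 1.** Let $d\ge2$, $\nu>0$, $r\ge1$ and $\eta>0$. Let $X_\mu$, $\mu\in\mathbb R^m$, be a smooth family of vector fields on a closed manifold $M$, where $m=0$ is allowed. Put $I=[-1,1]^m$.

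There are trigonometric polynomials $f_0,\dots,f_m$ and numbers $\tau,\delta>0$ with the following property. For every $h$ with $\|h\|_{H^{s-1}}<\delta$, there are $C^r$ families of embeddings $\Phi_\mu:M\to H^s$ and of vector fields $Y_\mu$ on $M$, for $\mu\in I$, such that:

1. $\|Y-X\|_{C^r(M\times I)}<\eta$.
2. For every trajectory $\xi(t)$ of $Y_\mu$, the function $\Phi_\mu(\xi(\tau t))$ solves (NS) with force $f_0+h+\sum_i\mu_if_i$.
3. $\Phi_\mu(M)$ is attracting in $H^s$.

**Corollary 2.** Fix $d\ge2$ and $\nu>0$.

(a) Every hyperbolic attractor of a smooth flow on a closed manifold is orbit equivalent to an attractor of (NS), for all $f$ in a nonempty open subset of $H^{s-1}$. Its basin is open in $H^s$.

(b) For every $n\ge1$ there is a nonempty open set of forces for which (NS) has an attracting $(2n+1)$-manifold carrying a transitive Anosov flow. Along *every* solution starting near it, the linearized equation has an $n$-dimensional space of exponentially growing solutions.

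(c) For every $n$ there is a nonempty open set of forces with an attracting invariant $n$-torus.

(d) For some trigonometric polynomial force, (NS) has infinitely many asymptotically stable periodic orbits.

The attractors are local, and the force depends on $\nu$ and on the prescribed dynamics. We make no claim about a fixed force as $\nu\to0$.

### Method

We follow the strategy of Barrientos, Ibáñez and Rodríguez [1]; see also [12]. One finds a degenerate equilibrium, rescales its unfolding to a quadratic limit family, and transfers the persistent dynamics of that family back. The main difficulty is to find such an equilibrium in (NS) with all remaining directions stable.

Rescaling velocity and time, we take $\nu=1$ from now on. Let $\mathbb P$ be the Leray projection, and put
$$B(u,v)=-\tfrac12\mathbb P\operatorname{div}(u\otimes v+v\otimes u),\qquad L_U=\Delta+2B(U,\cdot).$$
Every smooth $U$ is a steady state for the force $f_U=-\Delta U-B(U,U)$, and $L_U$ is the linearization there.

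**Theorem 3.** Let $Q_*:\mathbb R^N\to\mathbb R^N$ be any homogeneous quadratic map, and let $\eta>0$. There is a trigonometric polynomial $U$ such that:

1. Zero is a semisimple eigenvalue of $L_U$ of multiplicity $N$. The rest of the spectrum lies in $\operatorname{Re}z<-\frac12$.
2. If $\Pi$ is the spectral projection onto $\ker L_U$, there is an isomorphism $\phi:\mathbb R^N\to\ker L_U$ with
$$|\phi^{-1}\Pi B(\phi\xi,\phi\xi)-Q_*(\xi)|\le\eta|\xi|^2 .$$

Section 3 shows that a rapidly oscillating $U$ acts on large scales as a prescribed first-order operator. This is a rigorous form of the anisotropic kinetic alpha effect of Frisch, She and Sulem [9]. The use of modulated waves to prescribe a stress is borrowed from convex integration [7].

Section 4 designs the first-order operator. It has a large skew-adjoint part which, in the spirit of [6], averages away all couplings except those between two families of shear flows. The surviving couplings can be prescribed freely.

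## 2. Conventions

The measure on $\mathbb T^d$ has mass one, and $P_k$ is the orthogonal projection onto the hyperplane perpendicular to $k$. Spaces are complexified in spectral arguments.

Let $W^\sigma$ be the space of divergence-free mean-zero fields with finite norm $\sum_k|k|^\sigma|\hat w_k|$. Write $\|\cdot\|_{\sigma\to\sigma'}$ for operator norms between these spaces. Such norms can be computed by testing on single Fourier modes. The map $B:W^0\times W^0\to W^{-1}$ is bounded.

Our operators have the form $L=\Delta+A$, where $A$ is $\mathbb P$ composed with a first-order operator with trigonometric polynomial coefficients. They have compact resolvent and smooth generalized eigenfunctions. Their spectra are therefore the same in all the spaces $W^\sigma$ and $H^\sigma$.

Put
$$\Omega=\{\operatorname{Re}z\ge-\tfrac12,\ |z|\ge\tfrac14\},\qquad \Gamma=\{|z|=\tfrac14\}.$$
Call $L$ *split* if it has no spectrum in $\Omega$. Its Riesz projection is then $\Pi=\frac1{2\pi i}\oint_\Gamma(z-L)^{-1}dz$.

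Let $\Theta$ be the ball of real $N\times N$ matrices of operator norm at most $\frac18$.

## 3. Fast oscillations produce first-order operators

Let $\mathcal T$ be the real span of the operators
$$w\mapsto\mathbb P\operatorname{div}\big[t(x)\,(v\cdot w)\,(a\otimes a-b\otimes b)\big]. \tag{2}$$
Here $t$ is a real trigonometric polynomial, $a,b\in\mathbb Z^d\setminus\{0\}$ are orthogonal and of equal length, and $v\in\operatorname{span}(a,b)$.

**Proposition 4.** Let $\theta\mapsto A_\theta\in\mathcal T$ be affine, and suppose that $\Delta+A_\theta$ is split for all $\theta\in\Theta$. For large integers $\lambda$ there are real trigonometric polynomials $U_{\lambda,\theta}$, affine in $\theta$, such that every $L_{U_{\lambda,\theta}}$ is split and
$$\sup_{z\in\Gamma,\ \theta\in\Theta}\big\|(z-L_{U_{\lambda,\theta}})^{-1}-(z-\Delta-A_\theta)^{-1}\big\|_{-1\to0}\longrightarrow0\qquad(\lambda\to\infty).$$

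*Proof.* All estimates are uniform in $\theta$, which we omit.

**Step 1: the flow.** The vectors $3a\mp b$ span the plane of $a,b$, and replacing $b$ by $-b$ does not change $a\otimes a-b\otimes b$. So $A$ is a finite sum of terms (2) with data $t_\ell,a_\ell,b_\ell$ and $v_\ell=3a_\ell-b_\ell$. Put
$$c_\ell=-2a_\ell-b_\ell,\qquad \mathcal K_\ell=\{\pm a_\ell,\pm b_\ell,\pm c_\ell\},\qquad\mathcal K=\bigcup_\ell\mathcal K_\ell .$$
Multiplying each pair $(a_\ell,b_\ell)$ by an integer and rescaling $t_\ell$, we arrange that $|a_{\ell+1}|>4|c_\ell|$.

A nonzero sum of elements of $\mathcal K_\ell$ has length at least $|a_\ell|$. Hence a vanishing sum of at most four elements of $\mathcal K$ splits into vanishing sums within the sets $\mathcal K_\ell$. Each element of $\mathcal K_\ell$ has odd coordinate sum in the basis $a_\ell,b_\ell$, and the integer relations among $a_\ell,b_\ell,c_\ell$ are the multiples of $(2,1,1)$. Therefore:

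> (∗) No sum of one or three elements of $\mathcal K$ vanishes. A vanishing sum of four elements consists either of two opposite pairs, or of a quartet $\pm(a_\ell,a_\ell,b_\ell,c_\ell)$ in some order.

In the $\ell$-th plane, let $K\mapsto K^\perp$ be the rotation taking $a_\ell$ to $b_\ell$. Set $n_K=n_{-K}=K^\perp$ for $K=a_\ell,b_\ell,c_\ell$. Define
$$\psi_{\pm a_\ell}=\psi_{\pm b_\ell}=1,\qquad \psi_{\pm c_\ell}=\mp\tfrac{5i}4|a_\ell|^2t_\ell,\qquad U=\lambda^{3/4}\,\mathbb P\sum_{K\in\mathcal K}\psi_K(x)\,n_K\,e^{i\lambda K\cdot x}.$$
This field is real, and it has mean zero for large $\lambda$.

**Step 2: elimination of high frequencies.** Let $\operatorname{Re}z\ge-\frac12$, so that
$$\big|z+|k|^2\big|\ge\max\big(|k|^2/2,\ |z|/3\big)\qquad(k\neq0). \tag{3}$$
Let $E$ project onto the frequencies $|k|\le\lambda/4$. Put $C=2B(U,\cdot)$ and $G=(z-\Delta)^{-1}(1-E)$. Then
$$\|C\|_{0\to-1}=O(\lambda^{3/4}),\qquad\|G\|_{-1\to0}\le8/\lambda .$$
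Thus $J=(1-GC)^{-1}=1+O(\lambda^{-1/4})$ on $W^0$. Define
$$T=ECJE=\sum_{n\ge1}T_n,\qquad T_n=EC(GC)^{n-1}E .$$
For a constant $c_0$ independent of $z$ and $\lambda$,
$$\|T_n\|_{0\to-1}\le c_0^n\lambda^{1-n/4}. \tag{4}$$

With $w=Eu$, the equation $(z-L_U)u=h$ is equivalent to
$$u=J(w+Gh),\qquad(z-\Delta-T)w=E(h+CJGh).$$
So if $z-\Delta-T:W^1\to W^{-1}$ is invertible, then $z-L_U$ is invertible, and
$$(z-L_U)^{-1}=J\,(z-\Delta-T)^{-1}(1+ECJG). \tag{5}$$
Here we used $(z-\Delta-T)^{-1}(1-E)=G$. Note also that $\|CJG\|_{-1\to-1}=O(\lambda^{-1/4})$.

**Step 3: the first four terms.** By (∗), one or three applications of $C$ shift frequencies by at least $\lambda-O(1)$. Hence $T_1=T_3=0$.

For $n=2,4$, call $\mathbf K=(K_1,\dots,K_n)\in\mathcal K^n$ a *loop* if the partial sums $q_j=K_1+\dots+K_j$ are nonzero for $j<n$ and $q_n=0$. Given $y_0\in\mathbb C^d$, define
$$y_j=\frac{-i}{\zeta+|q_j|^2}P_{q_j}\big[(q_j\cdot y_{j-1})n_{K_j}+(q_j\cdot n_{K_j})y_{j-1}\big]\qquad(1\le j<n), \tag{6}$$
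$$F_{\mathbf K}(\zeta)y_0=n_{K_n}\otimes y_{n-1}+y_{n-1}\otimes n_{K_n}.$$
For a mode $w=y_0e^{ik\cdot x}$ with $0<|k|\le\lambda/8$, we claim that in $W^{-1}$
$$T_nw=-\lambda^{1-n/4}\,\mathbb P\operatorname{div}\sum_{\text{loops}}\psi_{K_1}\cdots\psi_{K_n}F_{\mathbf K}(z/\lambda^2)\,w+O\big(\lambda^{-n/4}|k||y_0|\big), \tag{7}$$
uniformly for $\operatorname{Re}z\ge-\frac12$.

To see this, expand each factor $C$ by choosing $K_j\in\mathcal K$ and a frequency $l_j$ of $\psi_{K_j}$. The cutoffs retain exactly the loops. The resulting term is the one displayed, except for two changes:

- $q_j$ is replaced by $q_j+(k+l_1+\dots+l_j)/\lambda$;
- $n_{K_j}$ is replaced by $P_{K_j+l_j/\lambda}n_{K_j}$.

Both changes have size $O(|k|/\lambda)$. The perturbed $q_j$ have length at least $\frac12$, and $\operatorname{Re}(z/\lambda^2)\ge-\frac18$. So the denominators in (6) have modulus at least $\frac18$, and (6) is uniformly Lipschitz under these changes. This proves (7).

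Replacing $\mathbf K$ by $-\mathbf K$ multiplies $y_j$ by $(-1)^j$. Hence $F_{-\mathbf K}=-F_{\mathbf K}$. If $\mathbf K$ consists of opposite pairs, the product of the $\psi$'s is unchanged, so these loops cancel in (7). For $n=2$ nothing remains. For $n=4$ only the quartets remain.

**Step 4: the quartet.** We sum $F_{\mathbf K}(0)$ over the twelve orderings of $(a,a,b,c)$. By scaling and rotation, take $a=(1,0)$, $b=(0,1)$, $c=(-2,-1)$.

The first step of (6) gives $y_1=-i(K_1\cdot y_0)|K_1|^{-2}K_1^\perp$. A later step from $q$ to $q+K$ sends $q^\perp$ to $-i\chi(q,K)(q+K)^\perp$, where
$$\chi(q,K)=\frac{\det(q,K)\,(|K|^2-|q|^2)}{|q+K|^4}.$$
This vanishes when $q$ and $K$ are parallel or have equal length. So orderings beginning with $(a,a)$, $(a,b)$ or $(b,a)$ contribute zero. So do those beginning with $(b,c)$ or $(c,b)$, since then $q_2=-2a$ and $K_3=a$.

The four remaining orderings begin with $(a,c)$ or $(c,a)$, and end with $(a,b)$ or $(b,a)$. We have
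$$\chi(a,c)=\chi(c,a)=\chi(a+c,a)=-1,\qquad\chi(a+c,b)=1,\qquad a+\tfrac c5=\tfrac{3a-b}5 .$$
Restoring the scale, the sum is
$$-\frac{2i}{5|a|^2}\big((3a-b)\cdot y_0\big)\,(a\otimes a-b\otimes b).$$
The negated quartet gives the opposite value. By the choice of $\psi_{\pm c_\ell}$, the main term of (7) for $n=4$ and $z=0$ is exactly $Aw$.

**Step 5: conclusion.** On modes with $|k|>\lambda/8$ we have $\|w\|_{W^0}\le8\lambda^{-1}\|w\|_{W^1}$. Use this with (4) on those modes, and use (7) on the others. We obtain
$$\|T_2\|_{1\to-1}=O(\lambda^{-1/2}),\qquad\|T-T_2\|_{0\to-1}=O(1),$$
uniformly for $\operatorname{Re}z\ge-\frac12$. We also obtain $\|T-A\|_{1\to-1}\to0$, uniformly for bounded $z$.

By (3), $\|(z-\Delta)^{-1}\|_{-1\to1}\le2$ and $\|(z-\Delta)^{-1}\|_{-1\to0}=O(|z|^{-1/2})$. A Neumann series therefore inverts $z-\Delta-T$ when $|z|\ge z_0$ and $\lambda$ is large, with $z_0$ independent of $\lambda$.

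On the compact set $\Omega\cap\{|z|\le z_0\}$, the operator $z-\Delta-T$ converges uniformly to the invertible operator $z-\Delta-A$. Formula (5) now gives both assertions. ∎

## 4. A model operator

### 4.1 Nonresonant dispersion

Choose $\alpha_1,\dots,\alpha_d\in(1,2)$ algebraically independent over $\mathbb Q$, with
$$\inf_{k\in\mathbb Z^2\setminus\{0\}}|k|^2\,|\alpha_1k_2+\alpha_2k_1|>0 . \tag{8}$$
Almost every choice works. Define
$$Dw=\mathbb P(\alpha_1\partial_1w_1,\dots,\alpha_d\partial_dw_d).$$
This is a skew-adjoint Fourier multiplier. It belongs to $\mathcal T$, because
$$d\,e_j\otimes e_j=\mathrm{Id}+\sum_{i\ne j}(e_j\otimes e_j-e_i\otimes e_i)$$
and $\mathbb P\operatorname{div}$ annihilates scalar multiples of $\mathrm{Id}$.

**Lemma 5.** The kernel of $D$ in $H^0$ is $Z=\{w:\partial_jw_j=0\text{ for each }j\}$. Each nonzero eigenvalue of $D$ occurs at only one wave vector.

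*Proof.* Fix $k\neq0$ and let $\mathcal J=\{j:k_j\ne0\}$. At this wave vector, $D$ annihilates $e_j$ for $j\notin\mathcal J$. Its other eigenvalues are the numbers $i\omega$, where $\omega$ is an eigenvalue of the compression of $\operatorname{diag}(\alpha_jk_j)_{j\in\mathcal J}$ to the hyperplane perpendicular to $k$. These $\omega$ are the roots of
$$F_k(\omega)=\sum_{j\in\mathcal J}k_j^2\prod_{l\in\mathcal J\setminus\{j\}}(\alpha_lk_l-\omega).$$
By algebraic independence,
$$F_k(0)=\Big(\prod_{l\in\mathcal J}k_l\Big)\sum_{j\in\mathcal J}k_j\prod_{l\in\mathcal J\setminus\{j\}}\alpha_l\ne0. \tag{9}$$
This identifies the kernel.

Now let $|\mathcal J|\ge2$. In the variables $y_l=\alpha_lk_l-\omega$, the polynomial $F_k$ has degree one in any given $y_j$. Its two coefficients are coprime: one is $k_j^2\prod_{l\ne j}y_l$, and no $y_l$ divides the other. So $F_k$ is irreducible in $\mathbb Q[\alpha,\omega]$, and by Gauss's lemma it is irreducible over $\mathbb Q(\alpha)$.

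Suppose that $F_k$ and $F_{k'}$ share a root. Then they are proportional, and the factor is rational because their leading coefficients are integers. By (9), $k'=tk$ for some $t$. The roots of $F_{tk}$ are $t$ times those of $F_k$. The roots of $F_k$ have sum $\sum_j\alpha_jk_j(1-k_j^2/|k|^2)\neq0$. Hence $t=1$. ∎

The orthogonal projection $P_Z$ onto $Z$ averages the $j$-th component over $x_j$. It satisfies $P_Z\mathbb P=P_Z$.

### 4.2 Coupling the shear flows

Let $p_j=5^j$ for $1\le j\le N$, and let $\kappa>0$ be a constant to be chosen. Put
$$u_j=\cos(p_jx_2)e_1,\qquad v_j=\kappa\cos(p_jx_1)e_2,\qquad u_j^*=u_j+\kappa^{-2}v_j,$$
$$\iota\xi=\sum_j\xi_j(u_j+v_j),\qquad\rho w=\big(\langle w,u_j^*\rangle\big)_{j\le N}.$$
Then $\rho\iota=1$ and $\rho(u_j-v_j)=0$.

For $\theta\in\Theta$, let $m_{ij}=p_i^2\delta_{ij}+\theta_{ij}$. Define
$$t_1=2\kappa\sum_{i,j}\frac{m_{ij}}{p_i}\sin(p_ix_1)\cos(p_jx_2),\qquad t_2=\frac2\kappa\sum_{i,j}\frac{m_{ij}}{p_i}\sin(p_ix_2)\cos(p_jx_1),$$
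$$t_3=\sum_i\sum_{j\le l}c_{ijl}\sin\big(p_ix_1+(p_j+p_l)x_2\big),$$
with real constants $c_{ijl}$ to be chosen. Let
$$S=e_1\otimes e_2+e_2\otimes e_1,\qquad S'=e_1\otimes e_1-e_2\otimes e_2,$$
$$A'_\theta w=\mathbb P\operatorname{div}[(t_1w_1+t_2w_2)S],\qquad A''w=\kappa\,\mathbb P\operatorname{div}[t_3w_1S'].$$
Both operators lie in $\mathcal T$: use $(a,b)=(e_1+e_2,e_1-e_2)$ for $S$, and $(a,b)=(e_1,e_2)$ for $S'$. The model operator is
$$L_{\Lambda,\theta}=\Delta+\Lambda D+A_\theta,\qquad A_\theta=A'_\theta+A'',$$
with $\Lambda$ large.

We first analyse $L_{\infty,\theta}=\Delta+P_ZA_\theta$ on $Z$. We have $P_ZA''=0$. Writing $\langle\cdot\rangle_j$ for the average over $x_j$, we get
$$P_ZA_\theta w=\partial_2\langle t_2w_2\rangle_1\,e_1+\partial_1\langle t_1w_1\rangle_2\,e_2\qquad(w\in Z).$$
This sends $u_j$ to $\sum_im_{ij}v_i$, and $v_j$ to $\sum_im_{ij}u_i$.

Let $k$ range over the integer vectors with $k_1=k_2=0$, including $k=0$. Then $L_{\infty,\theta}$ acts as follows:

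- On the span of the fields $(u_j+v_j)e^{ik\cdot x}$, it has matrix $\theta-|k|^2$.
- On the span of the fields $(u_j-v_j)e^{ik\cdot x}$, it has matrix $-2\operatorname{diag}(p_j^2)-\theta-|k|^2$.
- On the orthogonal complement of all these spaces in $Z$, it equals $\Delta$.

So $L_{\infty,\theta}$ has no spectrum in $\Omega$. Its Riesz projection, composed with $P_Z$, is $\iota\rho$, and $L_{\infty,\theta}\iota=\iota\theta$.

**Lemma 6.** For large $\Lambda$, the operator $L_{\Lambda,\theta}$ is split for all $\theta\in\Theta$. As $\Lambda\to\infty$,
$$(z-L_{\Lambda,\theta})^{-1}\to(z-L_{\infty,\theta})^{-1}P_Z$$
in the operator norm of $H^0$, uniformly on $\Gamma\times\Theta$.

*Proof.* Consider sequences $\Lambda_n\to\infty$, $\theta_n\to\theta$ and $z_n\in\Omega$, with
$$(z_n-L_{\Lambda_n,\theta_n})w_n=h_n,$$
where $w_n$ is bounded and $h_n\rightharpoonup h$ in $H^0$. Since $D$ is skew-adjoint,
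$$\operatorname{Re}z_n\|w_n\|^2+\|\nabla w_n\|^2\le c\|w_n\|\|\nabla w_n\|+\|h_n\|\|w_n\|.$$
So $w_n$ is bounded in $H^1$, and along a subsequence $w_n\to w$ in $H^0$.

Take an orthonormal basis of Fourier modes $b$ with $Db=i\omega b$ and $\Delta b=-|k|^2b$. For each such $b$,
$$(z_n-i\Lambda_n\omega+|k|^2)\langle w_n,b\rangle\longrightarrow\langle A_\theta w+h,b\rangle. \tag{10}$$

Suppose first that $\|w_n\|=1$ and $h_n\to0$. Choose $b$ with $\langle w,b\rangle\ne0$, and call its $D$-eigenvalue $i\omega_0$. By (10), $z_n-i\Lambda_n\omega_0$ converges to some $z'$ with $\operatorname{Re}z'\ge-\frac12$.

For $\omega\ne\omega_0$ the first factor in (10) tends to infinity. So $w$ lies in the $i\omega_0$-eigenspace of $D$. By (10) again, $z'$ is an eigenvalue of the compression of $\Delta+A_\theta$ to that eigenspace. There are two cases.

- If $\omega_0\ne0$, the eigenspace involves a single wave vector $k$, by Lemma 5. The compression of $A_\theta$ vanishes because $t_1,t_2,t_3$ have mean zero. So $z'=-|k|^2\le-1$, a contradiction.
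- If $\omega_0=0$, then $z'=\lim z_n\in\Omega$ is an eigenvalue of $L_{\infty,\theta}$, again a contradiction.

Hence for large $\Lambda$ the resolvents exist and are uniformly bounded on $\Omega\times\Theta$.

Now let $z_n\to z$ in $\Gamma$, and let $h_n\rightharpoonup h$ be arbitrary. Then $w_n$ is bounded, and (10) shows that every limit point $w$ lies in $Z$ and solves $(z-L_{\infty,\theta})w=P_Zh$. By compactness, $(z_n-L_{\infty,\theta_n})^{-1}P_Zh_n$ converges strongly to the same $w$. Since the sequences were arbitrary, the resolvents converge uniformly in norm. ∎

### 4.3 The reduced quadratic term

Let $L$ be a real split operator such that $\Pi$ has rank $N$ and $\rho\Pi\iota$ is invertible. Define
$$R(L)=\rho L\Pi\iota=\frac1{2\pi i}\oint_\Gamma z\,\rho(z-L)^{-1}\iota\,dz,$$
$$Q(L)(\xi)=(\rho\Pi\iota)^{-1}\rho\,\Pi B(\Pi\iota\xi,\Pi\iota\xi).$$
The map $\phi=\Pi\iota$ is an isomorphism onto the range of $\Pi$, with inverse $(\rho\Pi\iota)^{-1}\rho$. So $R(L)=0$ implies $L\Pi=0$, and $Q(L)$ is then the quadratic map appearing in Theorem 3.

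By Lemma 6, these definitions apply to $L_{\Lambda,\theta}$ for large $\Lambda$, and
$$\Pi\to\iota\rho,\qquad R(L_{\Lambda,\theta})\to\theta\qquad\text{uniformly on }\Theta. \tag{11}$$

**Lemma 7.** Given $Q_*$ and $\eta>0$, the constants $c_{ijl}$ and $\kappa$ can be chosen so that the following holds. For all large $\Lambda$ and every $\theta\in\Theta$ with $R(L_{\Lambda,\theta})=0$,
$$\sup_{|\xi|=1}|\Lambda Q(L_{\Lambda,\theta})(\xi)-Q_*(\xi)|<\eta .$$

*Proof.* Fix the constants for the moment. Take any sequence $\Lambda\to\infty$ with corresponding zeros $\theta$, and write $L=L_{\Lambda,\theta}$. By (11), $\theta\to0$. We compute $\lim\Lambda Q(L)$.

*Reduction to the plane.* Call a field planar if it has only the components $w_1,w_2$ and depends only on $x_1,x_2$. The orthogonal projection onto planar fields commutes with $L$. On the orthogonal complement, $\Pi$ is a projection tending to zero in norm, so it vanishes there for large $\Lambda$. We may therefore work with planar fields.

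Let $k^\perp=(-k_2,k_1)$. On the mode $k^\perp e^{ik\cdot x}$, the operator $D$ is multiplication by
$$i\,k_1k_2(\alpha_1k_2+\alpha_2k_1)/|k|^2. \tag{12}$$
By (8), $D^{-1}$ is continuous on the smooth planar fields orthogonal to $Z$.

*Expansion of the null vectors.* Put $\varphi=\Pi\iota\xi$ and $\varphi^*=\Pi^*u_i^*$. Then $L\varphi=0$ and $L^*\varphi^*=0$. The $i$-th component of $\rho\Pi B(\varphi,\varphi)$ is $\langle B(\varphi,\varphi),\varphi^*\rangle$.

Pairing $L\varphi=0$ with $(-\Delta)^\sigma\varphi$ removes the term $\Lambda D$ and gives $\|\varphi\|_{H^{\sigma+1}}\le c_\sigma\|\varphi\|_{H^\sigma}$, uniformly in $\Lambda$. The same holds for $\varphi^*$. Hence $\varphi\to\iota\xi$ and $\varphi^*\to u_i^*$ in $C^\infty$. Applying $1-P_Z$ to the two equations gives, in $C^\infty$,
$$\Lambda(1-P_Z)\varphi\to y:=-D^{-1}(1-P_Z)A_0\iota\xi,$$
$$\Lambda(1-P_Z)\varphi^*\to y^*:=D^{-1}(1-P_Z)A_0^*u_i^* .$$

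Planar elements of $Z$ have the form $(g(x_2),\tilde g(x_1))$, with $g,\tilde g$ of mean zero. The form $\langle B(\cdot,\cdot),\cdot\rangle$ vanishes on any three of them. Therefore
$$\Lambda Q(L)_i(\xi)\to\langle B(\iota\xi,\iota\xi),y^*\rangle+2\langle B(\iota\xi,y),u_i^*\rangle. \tag{13}$$

*Only one term survives.* Call a field odd if all its wave vectors have $k_1+k_2$ odd. The trilinear form vanishes on three odd fields. The fields $\iota\xi$ and $u_i^*$ are odd, and oddness is preserved by $A'_0$, its adjoint, $P_Z$ and $D^{-1}$. So $A'_0$ contributes nothing to (13). Also $(A'')^*u_i^*=0$, since $P_ZA''=0$.

The limit (13) thus equals $2\langle B(\iota\xi,Y),\kappa u_i^*\rangle$, where
$$Y=-D^{-1}\mathbb P\operatorname{div}(t_3gS'),\qquad g=\sum_j\xi_j\cos(p_jx_2).$$
The field $Y$ does not depend on $\kappa$. Moreover $\iota\xi=ge_1+O(\kappa)|\xi|$ and $\kappa u_i^*=\cos(p_ix_1)e_2+O(\kappa)$. Integrating by parts, the limit is
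$$-p_i\int g\,Y_2\sin(p_ix_1)\,dx+O(\kappa)|\xi|^2. \tag{14}$$

*Evaluation.* For a scalar function $h$, the Fourier coefficient of $\mathbb P\operatorname{div}(hS')$ is $-2ik_1k_2|k|^{-2}\hat h_k\,k^\perp$. All wave vectors of $t_3g$ have $k_1k_2\ne0$. By (12), $Y_2$ is obtained from $t_3g$ by the real even multiplier
$$\beta(k)=\frac{2k_1}{\alpha_1k_2+\alpha_2k_1}.$$
Since the $p_j$ are powers of $5$, the equation $p_j+p_l=\pm p_a\pm p_b$ forces both signs to be positive and $\{a,b\}=\{j,l\}$. So (14) equals
$$-\frac{p_i}8\sum_{j\le l}c_{ijl}\Big(\sum_{b\in\{j,l\}}\beta(p_i,p_b)\Big)\xi_j\xi_l+O(\kappa)|\xi|^2 .$$
The inner sums are positive. Choose the $c_{ijl}$ so that the main term is $(Q_*)_i(\xi)$. Then choose $\kappa$ so that the total error is at most $\eta|\xi|^2/2$. ∎

## 5. Proof of Theorem 3

Choose $c_{ijl}$ and $\kappa$ as in Lemma 7. Fix $\Lambda$ so large that Lemmas 6 and 7 apply, $R$ and $Q$ are defined, and $\|R(L_{\Lambda,\theta})-\theta\|\le\frac1{16}$ on $\Theta$.

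Apply Proposition 4 to the family $\Lambda D+A_\theta$, and write $\tilde L_{\lambda,\theta}=L_{U_{\lambda,\theta}}$. As $\lambda\to\infty$, the resolvents on $\Gamma$ converge uniformly as maps $W^{-1}\to W^0$, and so do the Riesz projections. In particular, the projections have rank $N$ for large $\lambda$. Since $B:W^0\times W^0\to W^{-1}$ is bounded,
$$R(\tilde L_{\lambda,\theta})\to R(L_{\Lambda,\theta}),\qquad Q(\tilde L_{\lambda,\theta})\to Q(L_{\Lambda,\theta})$$
uniformly on $\Theta$. All these functions are continuous in $\theta$.

For large $\lambda$, the map $\theta\mapsto\theta-R(\tilde L_{\lambda,\theta})$ sends $\Theta$ into itself. Brouwer's theorem gives $\theta_\lambda$ with $R(\tilde L_{\lambda,\theta_\lambda})=0$. So $U=U_{\lambda,\theta_\lambda}$ satisfies assertion 1.

Along a subsequence, $\theta_\lambda$ converges to a zero of $R(L_{\Lambda,\cdot})$. By Lemma 7, $\Lambda Q(L_U)$ is within $\eta$ of $Q_*$ for large $\lambda$ in this subsequence. Take $\phi=\Lambda\Pi\iota$. This multiplies the reduced quadratic map by $\Lambda$, and gives assertion 2. ∎

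## 6. Unfolding the singularity

We use two standard theorems.

**Fact A** (slow manifolds; [10, §6.1], [5]). Let $-L$ be sectorial on a Hilbert space $\mathcal X$, with the spectrum of $L$ in $\operatorname{Re}z\le-c<0$. Let $\mathcal Y$ be the domain of $(-L)^{1/2}$. Let $F:\mathbb R^n\times\mathcal Y\to\mathbb R^n$ and $G:\mathbb R^n\times\mathcal Y\to\mathcal X$ be smooth, with $C^{q+2}$ norms at most $C_0$. For small $\varepsilon>0$, the system
$$\dot\xi=\varepsilon F(\xi,y),\qquad\dot y=Ly+\varepsilon G(\xi,y)$$
has an invariant graph $y=\sigma(\xi)$, and $\|\sigma\|_{C^q}\to0$ as $\varepsilon\to0$, uniformly over such $F,G$. Every solution is within $Ce^{-\gamma t}\|y(0)-\sigma(\xi(0))\|$ of some solution on the graph, where $\gamma>0$.

Call a closed invariant submanifold of a flow in $\mathbb R^n$ *$q$-contracting* if, for some $b\ge0$ and $\beta>qb$, the linearized flow is $O(e^{b|t|})$ on its tangent bundle, and is $O(e^{-\beta t})$ for $t\ge0$ on its normal quotient bundle.

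**Fact B** (persistence; [8], [11]). Let $q\ge1$. A $q$-contracting $C^q$ manifold of a $C^q$ vector field is attracting in the sense of (1). Every $C^q$-close vector field has a $C^q$-close $q$-contracting invariant manifold. The same holds for families, with $C^q$ dependence on parameters.

Set $q=r+1$. Then $C^q$-close embeddings and ambient fields induce $C^r$-close vector fields on $M$. Parameters range over a neighbourhood of $I$, which we shrink when needed.

### 6.1 The quadratic limit family

The following lemma is a version of the classical device of treating monomials as new variables; compare [13, 20].

**Lemma 8.** There are $N$, a homogeneous quadratic map $Q_*$ on $\mathbb R^N$, and an affine map $g:\mathbb R^m\to\mathbb R^N$ such that
$$\dot\xi=Q_*(\xi)+g(\mu) \tag{15}$$
has a $C^q$ family of $q$-contracting invariant copies of $M$, on which the induced family is within $\eta/2$ of $X$ in $C^r$.

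*Proof.* Embed $M$ in some $\mathbb R^n$, and let $\operatorname{pr}$ be the nearest-point projection onto $M$. Along the field
$$X_\mu(\operatorname{pr}x)-\beta(x-\operatorname{pr}x),$$
the distance to $M$ decays exactly like $e^{-\beta t}$. So $M$ is $q$-contracting for large $\beta$.

Approximate this family in $C^q$ by a polynomial map $V(x,\mu)$, of degree at most $\delta_0$ with $\delta_0\ge1$. By Fact B, $\dot x=V(x,\mu)$ has manifolds of the required kind.

Introduce a variable $\xi_\gamma$ for each monomial $(x,\mu)^\gamma$ with $0\le|\gamma|\le\delta_0$. Each component $V_i$ is a linear form $\ell_i$ in these monomials. For $|\gamma|\ge2$, fix a splitting $\gamma=\gamma'+\gamma''$ into nonzero multi-indices. Define
$$r_0=\tfrac12(\xi_0^2-1),\qquad r_{e_i}=0\quad(i\le n),$$
$$r_{e_{n+j}}=\xi_0\xi_{e_{n+j}}-\mu_j,\qquad r_\gamma=\xi_0\xi_\gamma-\xi_{\gamma'}\xi_{\gamma''}\quad(|\gamma|\ge2).$$
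For a large constant $K$, consider
$$\dot\xi_\gamma=\sum_{i\le n}\gamma_i\,\xi_{\gamma-e_i}\,\ell_i(\xi)-Kr_\gamma .$$
This system has the form (15). The graph $\mathcal V_\mu=\{\xi_\gamma=(x,\mu)^\gamma\}$ is invariant and carries the flow of $V(\cdot,\mu)$.

Let $\mathbf r$ collect the $r_\gamma$ with $\gamma\notin\{e_1,\dots,e_n\}$. Locally $\mathcal V_\mu=\{\mathbf r=0\}$. On $\mathcal V_\mu$, the derivative $\mathcal N$ of $\mathbf r$ with respect to the corresponding variables is triangular with unit diagonal, when the variables are ordered by degree.

The linearized equation normal to $\mathcal V_\mu$ is $\dot{\mathbf r}=(-K\mathcal N+O(1))\mathbf r$, where the $O(1)$ term is independent of $K$. On a fixed compact set, a constant diagonal rescaling makes the symmetric part of $\mathcal N$ at least $\frac12$. So the contraction normal to $\mathcal V_\mu$ is arbitrarily strong for large $K$. The copies of $M$ inside $\mathcal V_\mu$ are then $q$-contracting in $\mathbb R^N$. ∎

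### 6.2 Proof of Theorem 1

Take $Q_*$ and $g$ from Lemma 8. Fix a ball $\mathcal B\subset\mathbb R^N$ whose interior contains the invariant manifolds. By Fact B there is $\eta_1>0$ such that every family $\eta_1$-close to (15) in $C^q$ on $\mathcal B$ has attracting copies of $M$ inside $\mathcal B$, with induced family within $\eta$ of $X$.

By Theorem 3, choose $U$ and $\phi$ such that $Q(\xi)=\phi^{-1}\Pi B(\phi\xi,\phi\xi)$ is $\eta_1/3$-close to $Q_*$ in $C^q(\mathcal B)$.

Trigonometric polynomials are dense and $\Pi$ has finite rank, so $\Pi$ maps them onto $\ker L_U$. Choose trigonometric polynomials $\tilde g(\mu)$, affine in $\mu$, with $\Pi\tilde g=\phi g$. Rescale by setting
$$f=f_U+\varepsilon^2\big(\tilde g(\mu)+\tilde h\big),\qquad u=U+\varepsilon(\phi\xi+y),\qquad\Pi y=0 .$$
Here $\tilde h$ ranges over a ball in $H^{s-1}$ so small that $|\phi^{-1}\Pi\tilde h|<\eta_1/3$. Equation (NS) becomes
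$$\dot\xi=\varepsilon\,\phi^{-1}\Pi\,\mathcal F,\qquad\dot y=L_Uy+\varepsilon(1-\Pi)\mathcal F,$$
where
$$\mathcal F=B(\phi\xi+y,\phi\xi+y)+\tilde g(\mu)+\tilde h .$$

Append the equation $\dot\mu=0$. Multiply $\mathcal F$ by a smooth cutoff in $|\xi|^2+|\mu|^2+\|y\|_{H^s}^2$ which equals one on a large ball. Since $B:H^s\times H^s\to H^{s-1}$ is bounded, Fact A applies with $\mathcal X=(1-\Pi)H^{s-1}$ and $\mathcal Y=(1-\Pi)H^s$.

On the invariant graph, in the slow time $\varepsilon t$, the equation for $\xi\in\mathcal B$ is
$$\xi'=Q(\xi)+g(\mu)+\phi^{-1}\Pi\tilde h+o(1).$$
The error tends to zero in $C^q$ as $\varepsilon\to0$, jointly in $(\xi,\mu)$ and uniformly in $\tilde h$. Fix $\varepsilon$ so that the error is less than $\eta_1/3$.

The reduced family then has the required copies of $M$. Lift them by
$$\xi\mapsto U+\varepsilon\big(\phi\xi+\sigma(\xi,\mu)\big).$$
This gives assertions 1 and 2, with $\tau=\varepsilon$ and $h=\varepsilon^2\tilde h$.

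For assertion 3, take a solution of the cut-off system starting at a small distance $d_0$ from $\Phi_\mu(M)$. By Fact A it is within $Cd_0e^{-\gamma t}$ of a solution on the graph. By Fact B that solution is within $C'd_0e^{-\gamma't}$ of a solution in $\Phi_\mu(M)$. In particular, the original solution stays in the region where the cutoff equals one. It is therefore a global solution of (NS), and it satisfies (1). ∎

## 7. Proof of Corollary 2

By (1), a compact set that is asymptotically stable within an attracting manifold is asymptotically stable in $H^s$.

**(a)** Hyperbolic attractors persist, up to orbit equivalence, under $C^1$-small perturbations [22]. Apply Theorem 1 with $m=0$. Taking $r\ge2$, the attractor also carries an SRB measure for the flow on the invariant manifold [4].

**(b)** Let $X$ be the suspension of the product of $n$ copies of the automorphism $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ of $\mathbb T^2$. For small $\eta$, the flow on $\mathcal M=\Phi(M)$ is transitive and Anosov, with unstable bundle $E^u$ of rank $n$.

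Differentiating (1) at $\mathcal M$ shows that the linearized flow decays exponentially on $H^s/T\mathcal M$. It is bounded for $t\geq0$ on $T\mathcal M/E^u$. Hence it is bounded on $H^s/E^u$, say by $C_1\ge1$.

In the splitting $E^u\oplus(E^u)^\perp$, the derivative of the time-$t_0$ map on $\mathcal M$ has the form $\left(\begin{smallmatrix}a&b\\0&c\end{smallmatrix}\right)$ with $\|c\|\le C_1$. Choose $t_0$ so that $a$ expands by at least $4C_1$. Then choose $\delta_1>0$ with $\delta_1\sup\|b\|\le1$.

The cone $\|w^\perp\|\le\delta_1\|w^u\|$ is mapped into the cone of slope $\delta_1/3$, and $\|w^u\|$ grows by a factor of at least $3$. Invariance of the cone and growth by a factor $2$ survive small perturbations of the derivative. By (1), they hold along every solution starting close enough to $\mathcal M$. The cone contains an $n$-dimensional subspace, which proves (b).

**(c)** Take $M=\mathbb T^n$.

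**(d)** Take a smooth one-parameter family of diffeomorphisms of $S^2$ that generically unfolds a quadratic homoclinic tangency of a dissipative saddle. Let $X_\mu$ be its suspension, and apply Theorem 1 with $r=4$ and $h=0$.

For small $\eta$, the return maps of $Y_\mu$ still generically unfold such a tangency. By the Newhouse–Robinson theorem [15, 17], every $C^4$ family with this property has a parameter value with infinitely many hyperbolic sinks. These sinks give infinitely many asymptotically stable periodic orbits of (NS) for the force $f_0+\mu f_1$. ∎
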